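\documentclass[a4paper,12pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{prp}{Proposition}[section]
\newtheorem{thm}[prp]{Theorem}
\newtheorem{lem}[prp]{Lemma}
\newtheorem{cor}[prp]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[prp]{Definition}
\newtheorem{rem}[prp]{Remark}
\newtheorem{exm}[prp]{Example}
\numberwithin{equation}{section}

\newcommand{\Real}{{\mathbb R}}
\newcommand{\Comp}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\D}{{\rm D}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\J}{{\mathcal J}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\one}{{\bf 1}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\id}{{\rm id}}
\newcommand{\ind}{{\rm ind}}
\newcommand{\Fix}{{\rm Fix}}
\newcommand{\Eu}{{\rm Eu}}
\newcommand{\Ev}{{\rm Ev}}
\newcommand{\pos}{{\rm pos}}
\newcommand{\e}{\varepsilon}
\newcommand{\tl}[1]{\widetilde{#1}}
\newcommand{\wh}[1]{\widehat{#1}}

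\title{Lefschetz cycles on formal centers and a fixed point formula for arbitrary holomorphic maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We compute the contribution of any compact fixed point component of a holomorphic map to the Lefschetz number of a constructible sheaf. The space and the component may be singular, and no condition is imposed on the differential. The answer is a finite sum of Chern--Segre numbers of Nash bundles, weighted by the multiplicities of a Lagrangian cycle over the formal center of the map.
\end{abstract}

\section{Introduction}

Our purpose is to determine the local terms of the Lefschetz fixed point formula for holomorphic maps, without any hypothesis of transversality or hyperbolicity. Let $X$ be a complex space, $\phi\colon X\to X$ a holomorphic map, $F$ a bounded $\Comp$-constructible complex on $X$ and $\Phi\colon\phi^{-1}F\to F$ a morphism. If $X$ is compact, the Lefschetz--Verdier formula, in the form given by Kashiwara \cite{Kashiwara}, reads
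\begin{equation}
\sum_{j}(-1)^j\tr\{H^j(X;F)\overset{\Phi}{\longrightarrow}H^j(X;F)\}=\sum_M c(F,\Phi)_M ,
\end{equation}
where $M$ runs through the connected components of the fixed point set. The local contribution $c(F,\Phi)_M$ is defined abstractly by Verdier duality, and the problem is to compute it.

Goresky--MacPherson \cite{G-M} solved this problem for weakly hyperbolic maps. When $X$ and $M$ are smooth and $1$ is not an eigenvalue of $\phi$ on the normal bundle, Matsui--Takeuchi \cite{M-T} encoded the contribution in a Lagrangian cycle in $T^*M$, the Lefschetz cycle. In the complex case they deduced that
\begin{equation}\label{eq:naive}
c(F,\Phi)_M=\int_M \tr(\Phi_x)\,d\chi(x),\qquad \tr(\Phi_x):=\sum_j(-1)^j\tr\, H^j(\Phi)_x ,
\end{equation}
extending a result of Kashiwara--Schapira \cite{K-S} on isolated fixed points. Ike--Matsui--Takeuchi \cite{I-M-T} settled the real analytic case under the same hypothesis. In the \'etale setting, formulas of this type are due to Fujiwara \cite{Fujiwara} for contracting correspondences and to Varshavsky \cite{Varshavsky} for transversal ones. Much less is known in the degenerate case. For constant coefficients on a manifold there is the excess intersection formula \cite{Fulton}, for the complement of a normal crossing divisor there is the logarithmic formula of Kato--Saito \cite{Kato-Saito}, and normal surfaces were treated by S.~Saito \cite{Saito}.

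There are two difficulties. First, the restriction of $F$ to $M$ no longer determines the contribution. For $\phi(z)=z+z^2$, the sheaf $\Comp_{\{z\neq0\}}$ has contribution $1$ at the origin, where its stalk vanishes. Secondly, specialization to the normal cone of $M$ now produces a non-compact fixed point set.

We overcome both by enlarging $M$. Let $M$ be any compact fixed point component and $\wh X$ the formal completion of $X$ along $M$. There is a largest invariant closed formal subspace $Y\subset\wh X$ on which $\phi$ is unipotent to every finite order. We call it the \emph{formal center}. It is divergent in general, but it carries the formal vector field $v=\log\phi$ and its flow $\phi^s$. A formal arc $x$ in $Y$ is joined to $\phi(x)$ by an orbit of this flow. Composing $\Phi$ with the parallel transport along the orbit, sufficiently far out, and taking the trace, we get a number $\theta(F,\Phi)(x)$ (Definition \ref{dfn:theta}). For $x\in M$ it equals $\tr(\Phi_x)$.

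For an irreducible closed formal subspace $V\subset Y$, let $\nu_V\colon\tl V\to V$ be its Nash blow-up, $\T_V$ the Nash tangent bundle and $\Eu_V$ the local Euler obstruction. We give $\Fix(\phi)$ its natural, possibly non-reduced, structure. Then $\nu_V^{-1}\Fix(\phi)$ is an ordinary compact complex space, and we can state our main result.

\begin{thm}\label{thm:main}
Let $X$ be any complex space and $M$ any compact connected component of the fixed point set of $\phi$. Then there is a unique finite expansion
\[
\theta(F,\Phi)=\sum_V n_V\,\Eu_V\qquad(n_V\in\Comp)
\]
over $\phi$-invariant irreducible closed formal subspaces $V$ of $Y$, and
\begin{equation}\label{eq:main}
c(F,\Phi)_M=\sum_V n_V\int c^*(\T_V)\cap s\bigl(\nu_V^{-1}\Fix(\phi),\,\tl V\bigr).
\end{equation}
Here $c^*$ is the total Chern class and $s$ is the Segre class.
\end{thm}

Neither $\phi$ nor $\Phi$ is assumed to be invertible, and they need only be defined near $M$. If $Y$ is just a nilpotent thickening of $M$, the theorem reduces to \eqref{eq:naive}. For $F=\Comp_X$ we have $\theta=1$, and we obtain an algebraic formula for the fixed point index on singular varieties of any dimension, a problem pointed out in \cite[Section 1]{I-M-T}. We do not treat real analytic maps or positive characteristic.

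The proof requires doing topology on the divergent space $Y$. By a theorem of Cluckers--Lipshitz--Robinson \cite{C-L-R}, the arcs of $Y$ form a definable set over a non-archimedean o-minimal field. In Section \ref{sec:3} we define local contributions over such a field by an elementary degree formula, following the plan of Dold's construction of the fixed point index \cite{Dold}. In Section \ref{sec:4} we show that the contribution localizes to $Y$. In Section \ref{sec:5} we attach to $\theta(F,\Phi)$ a Lagrangian cycle over $Y$, using the direct image of conormal cycles as in MacPherson \cite{MacPherson} and Kennedy \cite{Kennedy}. In Section \ref{sec:6} we prove a microlocal index theorem for this cycle, which extends the complex case of the one in \cite{M-T}. Finally, in Section \ref{sec:7} we deduce \eqref{eq:main} and give applications. The individual integrals in \eqref{eq:main} are formal versions of the Euler obstruction of a vector field of Brasselet--Schwartz \cite{B-S}. For a convergent vector field with an isolated zero, their microlocal and algebraic expressions were given by Liao--Zhang \cite{L-Z}, after Gonz\'alez-Sprinberg and Verdier \cite{G-S}.

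\section{Preliminary notions and results}\label{sec:2}

\subsection{Local contributions}

Our reference for sheaves is \cite{K-S}. Let $X$ be a locally compact subanalytic space, $U\subset X$ an open subset and $\phi\colon U\to X$ a continuous subanalytic map with compact fixed point set $M$. For an $\Real$-constructible complex $F$ and $\Phi\colon\phi^{-1}F\to F|_U$, the number $c(F,\Phi)_M$ is the image of $\id_F$ under
\begin{multline*}
{\rm Hom}(F,F)\simeq H^0_{\Delta_X}(X\times X;F\boxtimes\D F)\\
\longrightarrow H^0_M(U;\phi^{-1}F\otimes\D F)\overset{\Phi}{\longrightarrow}H^0_M(U;\omega_X)\longrightarrow\Comp .
\end{multline*}
We need the following standard consequences of this definition (cf.\ \cite[Section 9.6]{K-S}).
\begin{itemize}
\item[(C1)] The contribution is unchanged by homotopies of $(\phi,\Phi)$ with compact total fixed point set, and by direct images under closed embeddings which commute with the maps.
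\item[(C2)] For $u\colon F\to F'$ and $w\colon\phi^{-1}F'\to F|_U$, we have $c(F,w\circ\phi^{-1}u)_M=c(F',u\circ w)_M$. Indeed, both are the image of $u\in H^0_{\Delta_X}(X\times X;F'\boxtimes\D F)$.
\item[(C3)] At a non-degenerate fixed point $x$ of a $C^1$ map of a manifold, near which $F$ is locally constant, the contribution is ${\rm sgn}\det(\id-d\phi_x)\cdot\tr(\Phi_x)$.
\end{itemize}

\subsection{O-minimal fields}

Let $R$ be a real closed field with an o-minimal structure. Over $R$, all sets and maps are understood to be definable, and maps to be continuous. A \emph{space} is a locally closed subset of some $R^n$. The words compact, connected and proper have their definable meanings. We freely use triangulation, curve selection and Sard's theorem, as well as degrees, Euler classes, Borel--Moore homology and the Poincar\'e--Hopf theorem, all of which work over $R$ as over $\Real$ (see \cite{Coste}, \cite{vdD}, \cite{E-W}, \cite{P-S}).

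\begin{lem}\label{lem:squash}
Let $N$ be a compact set with a finite partition, and $\rho\colon N\to R_{\geq0}$ a map. For small $\delta>0$ there is a homotopy $h_u$ $(0\leq u\leq1)$ of $\{\rho\leq\delta\}$ into itself such that $h_1=\id$, $\rho\circ h_u=u\rho$, $h_u=\id$ on $\{\rho=0\}$, and $h_u$ preserves the pieces of the partition for $u>0$.
\end{lem}

\begin{proof}
By \cite[Theorem 4.5]{Coste}, there is a triangulation compatible with the partition for which $\rho$ is linear on simplices. Let $\delta$ be smaller than all positive values of $\rho$ at vertices. Write $x=(1-\lambda)x_0+\lambda x_1$, where $x_0$ (resp.\ $x_1$) is a convex combination of vertices with $\rho=0$ (resp.\ $\rho>0$). Then set $h_u(x)=(1-u\lambda)x_0+u\lambda x_1$.
\end{proof}

Except in Section \ref{sec:3}, $R$ will be the following field.

\begin{thm}[\cite{C-L-R}]\label{thm:CLR}
Let $R$ be the $t$-adic completion of the field of real Puiseux series in a positive infinitesimal $t$. Equip it with all functions $\sum_{k\geq0}f_k(x)t^k$ on $[-1,1]^n$, where the $f_k$ are real power series converging on a common polydisc of radius $>1$. Then the resulting structure is o-minimal.
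\end{thm}

Bounded real subanalytic sets and maps extend to $R$, and first-order statements about them are preserved \cite{D-M-M}. We set $K=R[\sqrt{-1}]$. It is a complete, algebraically closed, non-archimedean field, and we denote its valuation ring by $K^\circ$.

\subsection{Formal complex spaces and their arcs}

A formal complex space \cite{Bingener} is locally a closed subspace of the completion of an open set of $\Comp^n$ along an analytic subset $A$. For a closed polydisc $Q$ in such a chart, the ring $\OO(Q)$ is Noetherian by Frisch's theorem. Let $B_Q$ be its completion along $A$. The maximal ideals of $B_Q$ are the points $x\in Q\cap A$, and its complete local rings are $\Comp[[z-x]]$. Hence $B_Q$ is regular, and it is excellent by the Jacobian criterion \cite[Theorem 102]{Matsumura}. The restriction maps between such rings are regular.

Consequently, every construction for excellent $\mathbb Q$-schemes that commutes with regular base change can be carried out over the rings $B_Q$ and glued (cf.\ \cite[Theorem 1.1.13]{Temkin}). This applies to reduced structures, singular loci, blow-ups, and closures of constructible sets and of their images. The terms ``regular'' and ``nowhere dense'' will refer to the associated schemes.

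From now on, except in Section \ref{sec:3}, $X$ and $M$ are as in Theorem \ref{thm:main}, and $I$ is the reduced ideal of $M$. Our formal spaces are obtained from $\wh X$ by taking closed subspaces and blow-ups. (To describe flows, we also use their products with $\Comp$.) They are covered by finitely many charts, so their closed subspaces satisfy the descending chain condition. In particular, a reduced one is a finite union of irreducible ones, that is, of reduced subspaces which are not unions of two proper closed subspaces. The same gluing gives the following.

\begin{thm}[{\cite[Theorems 1.1.6 and 1.1.11]{Temkin}}]\label{thm:res}
Let $V$ be reduced and $D\subset V$ a nowhere dense closed subspace. Then there is a composite of blow-ups $W\to V$, with centers over $D\cup{\rm Sing}\,V$, such that $W$ is smooth and the inverse image of $D$ is a divisor supported on a union of smooth divisors $D_j$ with normal crossings. The construction commutes with regular morphisms.
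\end{thm}

\begin{dfn}
An \emph{arc} of a formal space $W$ is a point $w\in W$ together with a local $\Comp$-algebra homomorphism from the complete local ring at $w$ to $K^\circ$.
\end{dfn}

In a chart, the arcs are the points of $K^n$ which are infinitely near to $A$ and satisfy the equations of $W$. A reduced closed subspace is determined by its arcs, by the curve selection lemma for complete local rings. Patching the squared norms of local generators of $I$, we get a subanalytic function $\rho\geq0$ near $M$ which vanishes exactly on $M$. We denote by $W_\e$ the set of arcs with $\rho<\e$. The set $W_0=\{\rho=0\}$ is the extension to $R$ of the compact complex space underlying $W$.

\begin{lem}\label{lem:arcs}
Let $\e\in R_{>0}$ be sufficiently small.
\begin{enumerate}
\item[\rm(i)] $W_\e$ is a definable space. It has an embedding in some $R^N$ which is, in each chart, the restriction of a $C^3$ immersion. Morphisms induce definable differentiable maps, and blow-ups induce proper ones.
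\item[\rm(ii)] Let $V$ be irreducible of dimension $d$, and let $D\subsetneq V$ be a closed subspace containing ${\rm Sing}\,V$. Then $V_\e\setminus D_\e$ is a connected oriented manifold of dimension $2d$, dense in $V_\e$, and $\dim D_\e\leq2d-2$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $f=(f_1,\dots,f_l)$ generate the ideal of $A$ on a polydisc. By Cartan's Theorem B, a formal function on it has the form $g=\sum_\alpha g_\alpha f^\alpha$, with all $g_\alpha$ holomorphic on this polydisc. Thus
\[
g(z)=G(z,f(z)/t),\qquad G(z,w)=\sum_\alpha t^{|\alpha|}g_\alpha(z)w^\alpha .
\]
By Theorem \ref{thm:CLR}, $g$ is definable on the part $|f|\leq t$ of any smaller polydisc. By Taylor's formula it is $K$-differentiable, with the expected derivatives. Since $I\OO_W$ is an ideal of definition, $|f|\leq t$ holds on $W_\e$ for small $\e$. We now glue finitely many charts $z^\alpha$, and embed by $(\chi_\alpha,\chi_\alpha z^\alpha)_\alpha$, where the $\chi_\alpha$ are semialgebraic $C^3$ cut-off functions of $z^\alpha$. Blow-ups are proper because they are projective over each chart.

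(ii) Let $W\to V$ be a resolution. It is connected, since $V$ is the union of the images of its components. Hence $V$ has pure dimension and $D$ is nowhere dense, and we may assume that the inverse image of $D$ has normal crossings. By the implicit function theorem $W_\e$ is a manifold, oriented by its complex structure. By Lemma \ref{lem:squash} it retracts onto the connected set $W_0$. Now $V_\e\setminus D_\e$ is obtained from it by removing submanifolds of codimension two, and $W_\e\to V_\e$ is surjective. The bound on $\dim D_\e$ follows by applying this to the components of $D$.
\end{proof}

In topological statements we write $W$ for $W_\e$, call its arcs points, and decrease $\e$ whenever necessary. Thus sheaves, functions and maps on $W$ are germs along the compact set $W_0$.

\section{Local contributions over real closed fields}\label{sec:3}

In this section $R$ is any o-minimal field. A \emph{sheaf} on a space means a constructible sheaf of finite-dimensional vector spaces over the ordinary field $\Comp$. Concretely, it is a functor on the poset of open simplices of a triangulation, taken up to refinement. It has stalks $G_x$, and generization maps $G_x\to G_y$ for $y$ close to $x$, with which all morphisms commute.

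If a sheaf $A$ on $X\times[0,1]$ is locally constant on each $\{x\}\times(0,1]$, then transport along these segments defines a morphism
\begin{equation}\label{eq:transport}
A\longrightarrow{\rm pr}_X^{-1}(A|_{X\times\{1\}}).
\end{equation}
Indeed, the maps $A_{(x,u)}\to A_{(x,1)}$ are piecewise constant by cell decomposition. Given a curve tending to $x$, the set of $u$ at which they commute with generization is open and closed, and contains $1$.

An \emph{arrow} $(X,G)\to(X',G')$ consists of a map $f\colon U\to X'$, defined on an open subset $U\subset X$, and a morphism $f^{-1}G'\to G|_U$. We shall attach an index to every arrow from $(X,G)$ to itself whose fixed point set is compact.

\subsection{Monotone sheaves}

Inequalities between vectors are understood to hold in every coordinate. For $x\in R^m$ set $\pos(x)=\{j\mid x_j>0\}$. A functor $P$ on the poset of subsets of $\{1,\dots,m\}$ defines a sheaf on $R^m$ with stalks $P_x=P(\pos(x))$. We call such a sheaf \emph{monotone}, since it has natural maps $P_x\to P_y$ whenever $x\leq y$. These are special sheaves for the $\gamma$-topology of \cite[Section 3.5]{K-S}.

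\begin{lem}\label{lem:const}
Let $a<b$ be two maps from a set to $R^m$, and let $\Theta\colon b^{-1}P\to a^{-1}P$ be a morphism. Then the trace of $P_{a(z)}\to P_{b(z)}\overset{\Theta_z}{\to}P_{a(z)}$ is locally constant in $z$.
\end{lem}

\begin{proof}
For $z'$ close to $z$ we have $a(z')<b(z)$. Hence there are natural maps
\[
P_{a(z)}\overset{\alpha}{\longrightarrow}P_{a(z')}\overset{\beta}{\longrightarrow}P_{b(z)}\overset{\gamma}{\longrightarrow}P_{b(z')},
\]
and $\Theta_{z'}\gamma=\alpha\Theta_z$. Therefore $\tr(\Theta_{z'}\gamma\beta)=\tr(\alpha\Theta_z\beta)=\tr(\Theta_z\beta\alpha)$.
\end{proof}

Let $N\subset R^k$ be compact, $H\colon N\to R^k$ a map, $w\notin H(\partial N)$, and $\tau$ a $\Comp$-valued function which is constant on each connected component of $H^{-1}(w)$. We denote by $\deg_\tau(H,w)$ the sum of the local degrees of $H$ along these components, weighted by $\tau$. It is constant in a family $(H_s,w_s)$ with $w_s\notin H_s(\partial N)$, provided that $\tau$ is locally constant on the total set of solutions.

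\begin{dfn}\label{dfn:ind}
Let $(f,\Psi)$ be an arrow from $(R^m,P)$ to itself with compact fixed point set, and $N$ a compact neighborhood of this set. On $\{x<f(x)\}$, let $\tau(x)$ be the trace of $P_x\to P_{f(x)}\overset{\Psi_x}{\to}P_x$. For a small vector $a>0$ we set
\[
\ind(f,\Psi)=\deg_\tau\bigl((\id-f)|_N,\,-a\bigr).
\]
\end{dfn}

By Lemma \ref{lem:const}, this number does not depend on $a$ or $N$, and it is invariant under homotopies with compact total fixed point set.

\begin{lem}\label{lem:comm}
Let $f\colon(R^m,P)\to(R^n,P')$ and $g\colon(R^n,P')\to(R^m,P)$ be arrows between monotone sheaves such that $gf$ has compact fixed point set. Then $\ind(gf)=\ind(fg)$.
\end{lem}

\begin{proof}
Set $H(x,y)=(x-g(y),\,y-f(x))$. When $x\leq g(y)$ and $y\leq f(x)$, let $\tau(x,y)$ be the trace of
\[
P_x\longrightarrow P_{g(y)}\longrightarrow P'_y\longrightarrow P'_{f(x)}\longrightarrow P_x .
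\]
By Lemma \ref{lem:const} and the cyclic invariance of traces, $\tau$ is locally constant wherever one of the two inequalities is strict. For small $a,b>0$, the weighted degree of $H$ is therefore constant along the segment from $(-a,0)$ to $(0,-b)$. At the first end point we eliminate $y=f(x)$ and get $\ind(gf)$. At the second we get $\ind(fg)$.
\end{proof}

\subsection{General sheaves}

Near a compact subset, every pair $(X,G)$ is a retract of a monotone one. To see this, triangulate a compact neighborhood $N$, compatibly with $G$, as a subcomplex of the standard simplex $\Delta\subset R^m$. Let $P(\sigma)$ be $G(\sigma)$ if $\sigma$ is a simplex of $N$, and zero otherwise. Let $q(x)\in\Delta$ be the normalized positive part of $x\in R^m$, and let $p$ be the composite of $q$ with a neighborhood retraction onto $N$. There is a morphism $p^{-1}G\to P$ which is the identity where $q(x)\in N$ and zero elsewhere. Together with the inclusion $i$ of $N$, it gives arrows
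\[
(X,G)\overset{i}{\longrightarrow}(R^m,P)\overset{p}{\longrightarrow}(X,G),\qquad pi=\id\ \text{ on ${\rm Int}\,N$}.
\]
For an arrow $\phi=(\phi,\Phi)$ with compact fixed point set, we define
\[
\ind(G,\Phi)=\ind(i\phi p).
\]
Any other retraction $(i',p')$ of a monotone pair gives the same number, by Lemma \ref{lem:comm} applied to $ip'$ and $i'\phi p$.

\begin{prp}\label{prp:ind}
The index has the following properties.
\begin{enumerate}
\item[\rm(i)] It depends only on the germ along the fixed point set, is additive over the components of this set, and vanishes if $\Phi=0$.
\item[\rm(ii)] It is homotopy invariant, and $\ind(gf)=\ind(fg)$.
\item[\rm(iii)] It is additive in exact sequences of sheaves compatible with $\Phi$.
\item[\rm(iv)] It is unchanged by restriction to a closed subset $V\supset{\rm supp}\,G$ with $\phi(V)\subset V$.
\item[\rm(v)] Let $L$ be a local system on $X$, and suppose that $\Lambda\colon\phi^{-1}L\to L$ has trace $c$ at every fixed point. Then $\ind(L\otimes G,\Lambda\otimes\Phi)=c\cdot\ind(G,\Phi)$.
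\item[\rm(vi)] For the constant sheaf on a manifold, it is the usual fixed point index.
\end{enumerate}
\end{prp}

\begin{proof}
(i) and (ii) follow from the monotone case, and (iii) follows from the exactness of $G\mapsto P$. For (iv), make $N\cap V$ a subcomplex. The two constructions then give the same $P$, and the same arrow on the set where $P\neq0$. For (v), note that $L$ is constant on the star of each simplex. Near the fixed point set, tensoring with $L$ therefore multiplies $\tau$ by $c$. For (vi), take for $P$ the constant sheaf and for $p$ a tubular projection.
\end{proof}

\begin{prp}\label{prp:compare}
For real subanalytic data as in Section \ref{sec:2}, we have
\[
c(F,\Phi)_M=\sum_j(-1)^j\,\ind(H^j(F),H^j(\Phi)).
\]
The right hand side is unchanged by extension to the field of Theorem \ref{thm:CLR}.
\end{prp}

\begin{proof}
By \cite[Theorem 8.1.11]{K-S}, for a suitable triangulation, $F|_N$ is represented by a bounded complex of sheaves which are constant on open simplices. The construction above gives a complex $P$ of monotone sheaves, the map $f=i\phi p$, and a morphism $\Psi$ which factors as $f^{-1}P\to f^{-1}i_*F\to P$. By (C2) and (C1), $c(P,\Psi)_M=c(F,\Phi)_M$. For $a>0$ the morphisms
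\[
(f-sa)^{-1}P\longrightarrow f^{-1}P\overset{\Psi}{\longrightarrow}P\qquad(0\leq s\leq1)
\]
form a homotopy. If $a$ is small and generic, the fixed points of $f-a$ lie in the $C^1$ locus of $f$, are non-degenerate, and lie on no coordinate hyperplane. Then (C3) gives exactly the alternating sum of the weighted degrees of Definition \ref{dfn:ind}. After extension of the field, the same points compute the index.
\end{proof}

We end this section with two further invariance properties.

\begin{lem}\label{lem:retract}
Let $y\colon X\to R^n$ be a map whose zero set $Y$ contains the fixed point set $M$ and satisfies $\phi(Y)\subset Y$. Suppose that there is a matrix $A$, with no eigenvalue in $[1,\infty)$, such that
\begin{equation}\label{eq:lin}
y(\phi(x))=Ay(x)+o(|y(x)|)\qquad(x\to x_0)
\end{equation}
for every $x_0\in M$. Then $\ind(G,\Phi)=\ind(G|_Y,\Phi|_Y)$.
\end{lem}

\begin{proof}
Let $N$ be a compact neighborhood of $M$ and set
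\[
N'=\{(x,\xi)\in N\times S^{n-1}\mid y(x)=|y(x)|\,\xi\}.
\]
Apply Lemma \ref{lem:squash} to the function $|y|$ on $N'$ and a partition adapted to $G$. The homotopy $h_u$ is the identity over $Y$, so it descends to $N$. By \eqref{eq:transport} we get a homotopy of arrows
\[
(h_u\phi)^{-1}G\longrightarrow\phi^{-1}G\longrightarrow G .
\]

We claim that its only fixed points near $M$ are those of $M$. Otherwise there is a curve $(x,u)$ with $x\notin Y$, $x=h_u\phi(x)$ and $x\to x_0\in M$. Along it, $y(x)/|y(x)|$ tends to a unit vector $\xi$, and $y(\phi(x))/|y(x)|$ tends to $A\xi$. From $|y(x)|=u|y(\phi(x))|$ we get $|A\xi|\geq1$. In $N'$, the point $\phi(x)$ tends to $(x_0,A\xi/|A\xi|)$, which is fixed by every $h_u$. Hence $x=h_u\phi(x)$ has the same limit. This means $A\xi=|A\xi|\,\xi$, contrary to the hypothesis.

We may therefore replace $\phi$ by $h_0\phi$. This arrow factors through $(Y,G|_Y)$ and restricts to $(\phi|_Y,\Phi|_Y)$. The result follows from $\ind(gf)=\ind(fg)$.
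\end{proof}

\begin{lem}\label{lem:modif}
Let $D\subset X$ be a closed subset with $\phi(D)\subset D$ and $G|_D=0$. Let $\pi\colon X'\to X$ be a proper surjection which is a homeomorphism over $X\setminus D$, and suppose that $\phi$ lifts to a map $\phi'$ of $X'$. Then $\ind(\pi^{-1}G,\pi^{-1}\Phi)=\ind(G,\Phi)$.
\end{lem}

\begin{proof}
Let $N$ be a compact neighborhood of the fixed point set, and let $\rho$ be the pull-back to $X'$ of the distance to $D$. Apply Lemma \ref{lem:squash} to $\rho$ over a compact neighborhood of $N\cup\phi(N)$. Set
\[
r'_u(x)=h_{\max(u,\,\beta(\rho(x)))}(x),
\]
where $\beta$ increases from $0$ on $[0,\delta]$ to $1$ on $[2\delta,\infty)$. This homotopy extends by the identity and descends to a homotopy $r_u$ in $X$. For small $\delta$ it is so close to the identity that $r_u\phi$ has no fixed point on $\partial N$. Using \eqref{eq:transport}, we may thus replace $\phi$ and $\phi'$ by $r_0\phi$ and $r'_0\phi'$.

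The map $r_0\phi$ sends a neighborhood of $D\cap N$ into $D$. Hence the fixed points in $D$ form an open and closed part of the fixed point set, near which $(r_0\phi)^{-1}G=0$. They contribute nothing, and the same is true over $D$ in $X'$. Near the remaining fixed points, $\pi$ identifies the two arrows.
\end{proof}

\section{Localization to the formal center}\label{sec:4}

\subsection{The formal center}

We return to the situation of Theorem \ref{thm:main}. Since $\phi|_M=\id$, the operator $\phi^*$ is an endomorphism of each sheaf $\OO_X/I^k$, and it is $\OO_M$-linear on $I^k/I^{k+1}$. A coherent sheaf on the compact space $M$ has a finite-dimensional algebra of endomorphisms. Hence $\phi^*$ satisfies a polynomial equation with constant coefficients on $\OO_X/I^k$.

Let $e_\lambda$ $(\lambda\in\Comp)$ be the projectors onto its generalized eigenspaces. They pass to the limit $\OO_{\wh X}$, where $\sum_\lambda e_\lambda=\id$ in the $I$-adic sense. We say that a section in the image of $e_\lambda$ has \emph{weight} $\lambda$. As $\phi^*$ is a ring homomorphism, weights multiply.

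\begin{dfn}
Let $\J_Z$ (resp.\ $\J_Y$) be the ideal of $\OO_{\wh X}$ generated by the sections of weight $0$ (resp.\ of weights different from $1$). They define closed subspaces $Y\subset Z\subset\wh X$. We call $Y$ the \emph{formal center} of $\phi$ along $M$.
\end{dfn}

These ideals are coherent. Indeed, let $z_i$ be local embedding coordinates. Modulo any power of a maximal ideal, every function is a polynomial in the $e_\lambda z_i$, and a monomial of weight $0$ (resp.\ $\neq1$) has a factor of weight $0$ (resp.\ $\neq1$). So the ideals are generated by the corresponding $e_\lambda z_i$, and finitely many of these suffice because $B_Q$ is Noetherian. If $X$ is a manifold, we can choose formal coordinates among the $e_\lambda z_i$. In that case $Y$ is smooth, and its dimension is the algebraic multiplicity of the eigenvalue $1$ of $d\phi$.

Both ideals are stable under $\phi^*$. On $\OO_Z$ the weight $0$ does not occur, so $\phi|_Z$ is an automorphism. On $\OO_Y$ only the weight $1$ occurs, so $v=\log\phi^*$ is a well-defined derivation. Since $\phi^*-1$ is invertible on the sections of weight $\lambda\neq1$, the ideal of $\Fix(\phi)$ contains $\J_Y$. On $\OO_Y$, the operators $v$ and $\phi^*-1$ differ by an invertible factor and have the same image. Thus, near $M$,
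\begin{equation}\label{eq:zero}
\text{$\Fix(\phi)$ is the zero scheme of $v$ in $Y$.}
\end{equation}

We shall use two flows, $\phi^s$ on $Y$ and $g_s$ on $Z$, defined by
\begin{equation}
(\phi^s)^*=\exp(sv),\qquad g_s^*=\sum_{\lambda\neq0}|\lambda|^{\sqrt{-1}\,s}\,e_\lambda .
\end{equation}
Note that $g_s$ is the identity on $Y$. Modulo each $I^k$, these ring automorphisms are polynomials in $\phi^*$ whose coefficients are holomorphic in $s\in\Comp$. Hence they define morphisms $\Comp\times Y\to Y$ and $\Comp\times Z\to Z$, and they preserve every \emph{invariant} closed subspace, that is, every $V$ with $\phi(V)=V$. The irreducible components of an invariant subspace of $Y$ are again invariant, because the divisible group $\Comp$ acts trivially on any finite set.

\begin{lem}\label{lem:orbit}
Let $x\in Y$. The orbit $\phi^s(x)$ $(s\in K^\circ)$ either lies in a given closed subspace or meets it for only finitely many $s$. If $\phi^s(x)=x$ for some $s\neq0$, then $x\in M$.
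\end{lem}

\begin{proof}
For a formal function $f$ we have $f(\phi^s(x))=\sum_n(v^nf)(x)s^n/n!$, and the coefficients tend to $0$ in $K$. By Strassmann's theorem, such a series is zero or has finitely many zeros in $K^\circ$. If $\phi^s(x)=x$, then each coordinate of the orbit is constant on $s\Z$, hence constant. So $v(x)=0$.
\end{proof}

\begin{lem}\label{lem:gen}
Locally, each of $\J_Z$ and $\J_Y$ is generated by a finite column $y^\alpha$ of sections having weights $\lambda=0$, resp.\ $\lambda\neq1$, such that $\phi^*y^\alpha=A^\alpha y^\alpha$. Here the matrix $A^\alpha$ is congruent modulo $I$ to a constant Jordan matrix $A^\alpha_0$ with these weights on the diagonal. If the $\chi_\alpha$ are cut-off functions for a finite covering of $M$, then $y=(\chi_\alpha y^\alpha)_\alpha$ satisfies \eqref{eq:lin} with $A=\bigoplus_\alpha A_0^\alpha$.
\end{lem}

\begin{proof}
Let $\J$ be the ideal in question and $f$ a generator of weight $\lambda$. The sections $(\phi^*-\lambda)^jf$ of $\J$ tend to zero $I$-adically. By the Artin--Rees lemma, one of them lies in $I\J$. Adding the preceding ones to the generators proves the first assertion. For the second, note that $|y^\alpha|=O(|y|)$ near any $x_0\in M\cap{\rm supp}\,\chi_\alpha$, since all the columns generate the same ideal. Moreover $A^\alpha(x)\to A_0^\alpha$ and $\chi_\alpha(\phi(x))-\chi_\alpha(x)\to0$ as $x\to x_0$.
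\end{proof}

\subsection{The localization theorem}

A subset of $Z$ is called \emph{formally constructible} if it is a Boolean combination of closed subspaces. A sheaf is called so if it is locally constant on the members of a finite partition into such sets. The sheaves $H^j(F)|_Z$ are examples.

\begin{lem}\label{lem:fitting}
Let $G$ be a formally constructible sheaf on $Z$ and $\Phi\colon\phi^{-1}G\to G$ a morphism. Then there are formally constructible subsheaves $0=G_0\subset\dots\subset G_l\subset G$ such that $\Phi$ maps $\phi^{-1}G_n$ into $G_{n-1}$ and induces an isomorphism for $G'=G/G_l$.
\end{lem}

\begin{proof}
Let $G_n$ be the kernel of the $n$-th iterate of $\Phi$, so that its stalk at $x$ is the kernel of $G_x\to G_{\phi^{-n}(x)}$. We show that this increasing sequence is stationary on every irreducible $V\subset Z$. By Lemma \ref{lem:arcs}, each $G_n$ has a generic rank on $V$, and this rank is constant for $n\geq n_0$, say. Choose $D\subsetneq V$ such that $G/G_{n_0}$ is locally constant on $V\setminus D$. There, $G_n/G_{n_0}$ is a subsheaf of a local system which vanishes on a dense subset, so it is zero. We conclude by Noetherian induction on $D$.

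For large $l$, the induced map $G'_{\phi(x)}\to G'_x$ is therefore injective. Hence each set $A=\{x\mid\dim G'_x\leq k\}$ satisfies $\phi(A)\subset A$. It remains to see that a formally constructible set $A$ with this property satisfies $\phi(A)=A$. Let $\overline A$ be the smallest closed subspace containing $A$. The descending chain $\phi^n(\overline A)$ is stationary, so $\phi(\overline A)=\overline A$. The set $B=\overline A\setminus A$ has a smaller closure and satisfies $\phi^{-1}(B)\subset B$. By Noetherian induction, applied to $\phi^{-1}$, we get $\phi(B)=B$.
\end{proof}

By an \emph{invariant stratum} we mean a set $S=V\setminus D$, where $V\subset Y$ is irreducible, $D\subsetneq V$ contains ${\rm Sing}\,V$, and both are invariant.

\begin{lem}\label{lem:strat}
Let $V_0\subset Z$ be reduced and invariant. Consider a condition on pairs $(V,x)$, with $V\subset V_0$ a reduced closed subspace and $x\in V$. Assume that it is preserved by $\phi^{\pm1}$ and holds, for each $V$, outside a nowhere dense closed subspace. Then there are invariant closed subspaces $V_0\supset V_1\supset\dots\supset V_l=\emptyset$ such that $V_k\setminus V_{k+1}$ is regular and the condition holds for $(V_k,x)$ at all its points. If $V_0\subset Y$, each $V_k\setminus V_{k+1}$ is a finite disjoint union of invariant strata.
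\end{lem}

\begin{proof}
Given $V_k$, choose a nowhere dense $D\supset{\rm Sing}\,V_k$ outside which the condition holds. Then set $V_{k+1}=\bigcap_{n\in\Z}\phi^n(D)$, which is a finite intersection. For the last assertion, decompose $V_k$ into irreducible components.
\end{proof}

\begin{thm}\label{thm:loc}
Set $G^j=H^j(F)$, and let $G^{j\prime}$ be the quotient of $G^j|_Z$ given by Lemma \ref{lem:fitting}. Then
\[
c(F,\Phi)_M=\sum_j(-1)^j\,\ind(G^j|_Y,\Phi)=\sum_j(-1)^j\,\ind(G^{j\prime}|_Y,\Phi).
\]
\end{thm}

\begin{proof}
We fix $j$ and write $G=G^j$. By Proposition \ref{prp:compare} and locality, it suffices to compute the index of $G$ on the space of arcs of $\wh X$. Lemma \ref{lem:gen} for $\J_Z$ gives a nilpotent matrix $A$. Hence Lemma \ref{lem:retract} yields $\ind(G,\Phi)=\ind(G|_Z,\Phi)$. By Proposition \ref{prp:ind} (i) and (iii), replacing $G$ by $G'$ changes the index neither on $Z$ nor on $Y$. It remains to prove
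\[
\ind(G',\Phi)=\ind(G'|_Y,\Phi).
\]

Lemma \ref{lem:retract} does not apply directly, because there may be weights in $(1,\infty)$. We rotate them by $g_s$. Since $\phi^{-1}G'\simeq G'$, Lemma \ref{lem:strat} gives a filtration of $Z$ by invariant subspaces on whose differences $G'$ is locally constant. Thus $G'$ is locally constant along the orbits of $g_s$, and we get a homotopy of arrows
\[
(g_s\phi)^{-1}G'\simeq\phi^{-1}G'\longrightarrow G'\qquad(0\leq s\leq s_0),
\]
which is constant on $Y$.

Let $y^\alpha$ be the generators of $\J_Y$ in Lemma \ref{lem:gen}, omitting those of weight $0$. On $Z$ we have $y^\alpha\circ g_s\phi=D_sA^\alpha y^\alpha$, where $D_s$ is the diagonal matrix with entries $|\lambda|^{\sqrt{-1}\,s}$. At any arc, $D_sA^\alpha$ is infinitely near to a complex matrix whose eigenvalues have the form $\lambda|\lambda|^{\sqrt{-1}\,s}$ with $\lambda\neq0,1$ and $s\in\Real$. None of these is $1$. Hence a fixed point of $g_s\phi$ lies in $Y$, and so in $M$. The homotopy therefore preserves the index. For a small real $s_0>0$, the finitely many numbers $\lambda|\lambda|^{\sqrt{-1}\,s_0}$ avoid $[1,\infty)$. Applying Lemma \ref{lem:retract} to $g_{s_0}\phi$ completes the proof.
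\end{proof}

\begin{rem}
The flow $g_s$ plays the role which the $\Comp^\times$-conicness of the specialization plays in \cite[Corollary 9.6.16]{K-S} and \cite{M-T}.
\end{rem}

\section{Definition of Lefschetz cycles}\label{sec:5}

\subsection{The trace function}

Let $x\in Y$. The flow $\phi^s$ preserves the $t$-adic order of $\rho$. So, for small $\e$, the sheaves $H^j(F)$ are defined along the whole orbit of $x$. By Lemma \ref{lem:orbit}, this orbit stays in a single stratum of $F$, except at finitely many times. For all large real $s$, transport along it gives isomorphisms
\[
T\colon H^j(F)_{\phi^s(x)}\overset{\sim}{\longrightarrow}H^j(F)_{\phi^{s+1}(x)} .
\]

\begin{dfn}\label{dfn:theta}
The \emph{trace function} of $(F,\Phi)$ on $Y$ is
\[
\theta(F,\Phi)(x)=\sum_j(-1)^j\,\tr\bigl(H^j(\Phi)_{\phi^s(x)}\circ T\bigr)\qquad(s\gg0).
\]
\end{dfn}

\begin{lem}\label{lem:theta}
This number does not depend on $s\gg0$. There is a finite partition of $Y$ into invariant strata $S$, on each of which $\theta(F,\Phi)$ is a constant $\theta_S$.
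\end{lem}

\begin{proof}
By Lemma \ref{lem:strat}, we can partition $Y$ into invariant strata $S$ on which all the sheaves $L^j=G^{j\prime}|_S$ are local systems. Transport along the flow gives isomorphisms $T_s\colon L^j\to(\phi^s)^{-1}L^j$, and
\begin{equation}\label{eq:Psi}
\Psi^j_S=\Phi\circ T_1
\end{equation}
is an endomorphism of $L^j$. Its trace is constant, since $S$ is connected. For large $s$, the subsheaves $G_n$ of Lemma \ref{lem:fitting} are also locally constant along the orbit, and $\Phi\circ T$ is nilpotent on them. Hence $\theta(F,\Phi)=\sum_j(-1)^j\tr\,\Psi_S^j$ on $S$.
\end{proof}

\subsection{Conormal cycles}

Fix an embedding $Y\subset R^N$ as in Lemma \ref{lem:arcs}. Let $f\colon W\to Y$ be a proper morphism, with $W$ reduced of pure dimension $d$. By Lemma \ref{lem:arcs}, $W$ has a fundamental class. Let $E$ be a complex vector bundle of rank $d$ on $W$, with a linear map $E\to f^*TR^N$. We identify $E$ with its real dual by a metric. Pulling back covectors to $E$ then defines a section of $E$ over $f^*T^*R^N=W\times R^N$. Its localized Euler class is a Borel--Moore class of degree $N$ on its zero set. We denote by $[W,E]$ the direct image of this class in $T^*R^N|_Y$, supported on the image of the zero set.

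Let $\sigma$ be a section of $T^*R^N$ over an open subset of $Y$ whose graph meets this support in a compact set. We co-orient the graph by the fibers. Then the projection formula gives
\begin{equation}\label{eq:proj}
\sharp([\sigma]\cap[W,E])=e(E,\sigma),
\end{equation}
where $e(E,\sigma)$ is the localized Euler number of the section of $E$ induced by $\sigma$.

For an irreducible $V\subset Y$, we define the \emph{conormal cycle} by $[T_V^*]=[\tl V,\T_V]$. It is a fundamental class of the closure $T^*_V$ of the conormal bundle of the regular part of $V$.

We shall use generic smoothness in the following form. If $W$ is smooth and $V\subset Y$ is a reduced closed subspace, then the condition
\begin{equation}\label{eq:subm}
T_xV\subset{\rm Im}\,df_w\qquad\text{for all $w\in f^{-1}(x)$}
\end{equation}
holds for $x$ outside a nowhere dense closed subspace of $V$.

\begin{dfn}[cf.\ \cite{MacPherson}]
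For $x\in Y$, let $\sigma_x$ be the differential of $|z-x|^2$ on a small ball around $x$. The \emph{local Euler obstruction} of $V$ is $\Eu_V(x)=\sharp([\sigma_x]\cap[T_V^*])$.
\end{dfn}

To see that this is defined, apply \eqref{eq:subm} repeatedly to a resolution of $\tl V$. We get a stratification of $V$ whose conormal bundles cover $T_V^*$. The function $|z-x|^2$ has finitely many critical values on each stratum. Hence $\sigma_x$ meets $T^*_V$ only over $x$. By curve selection and a linear homotopy, any $C^1$ function $\geq0$ with an isolated zero at $x$ gives the same number. So $\Eu_V$ does not depend on the embedding, and it is the usual Euler obstruction when $V$ converges. Since $\Eu_V$ equals $1$ at the regular points of $V$ and $0$ outside $V$, these functions are linearly independent.

\begin{prp}\label{prp:push}
Let $W$ be smooth, and suppose that $\phi$ lifts to an automorphism of $W$. Then there are finitely many invariant irreducible subspaces $V\subset Y$ and integers $m_V$ such that
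\begin{equation}\label{eq:push}
[W,TW]=\sum_Vm_V[T^*_V],\qquad\chi(f^{-1}(x))=\sum_Vm_V\,\Eu_V(x).
\end{equation}
The first equality holds in the Borel--Moore homology of $\Sigma=\bigcup_VT^*_V$.
\end{prp}

\begin{proof}
By Lemma \ref{lem:strat}, we can partition $Y$ into invariant strata $V\setminus D$ on which \eqref{eq:subm} holds. Then $[W,TW]$ is supported on $\Sigma$.

The set $T^*_V$ is the image of a vector bundle over $\tl V$. Its part over a proper closed subspace of $V$ therefore has dimension at most $N-2$. Remove from $T_V^*$ its part over $D$ and its intersections with the other $T^*_{V'}$. What remains is a connected $N$-manifold, open in $\Sigma$, on which $[T^*_V]$ is an orientation class. The complement of all these manifolds in $\Sigma$ has dimension less than $N$. Hence the $[T_V^*]$ form a basis of $H^{\rm BM}_N(\Sigma;\Z)$, and the first equality follows.

Now intersect it with $\sigma_x$. The section of $TW$ induced by $\sigma_x$ is the gradient of $|f-x|^2$. By \eqref{eq:proj} and the Poincar\'e--Hopf theorem, the left hand side becomes the Euler characteristic of $\{|f-x|\leq\delta\}$ for small $\delta$. This equals $\chi(f^{-1}(x))$ by Lemma \ref{lem:squash}.
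\end{proof}

Let $S=V\setminus D$ be an invariant stratum, and let $W\to V$ be the resolution of Theorem \ref{thm:res}. By functoriality, the automorphism $(s,x)\mapsto(s,\phi^s(x))$ of $\Comp\times V$ lifts to $\Comp\times W$. Thus the flow lifts to $W$, and it preserves every $D_j$. Set $D_J=\bigcap_{j\in J}D_j$, with $D_\emptyset=W$, and let $f_J\colon D_J\to Y$ be the natural map. By inclusion and exclusion,
\begin{equation}\label{eq:incl}
\one_S(x)=\sum_J(-1)^{|J|}\chi(f_J^{-1}(x)).
\end{equation}
Proposition \ref{prp:push} now shows that $\one_S$ is an integral combination of Euler obstructions of invariant subspaces. Together with Lemma \ref{lem:theta}, this proves the first assertion of Theorem \ref{thm:main}.

\begin{dfn}
Write $\theta(F,\Phi)=\sum_Vn_V\Eu_V$. The \emph{Lefschetz cycle} of $(F,\Phi)$ along $M$ is
\[
LC(F,\Phi)_M=\sum_Vn_V\,[T_V^*].
\]
\end{dfn}

Under the hypotheses of \cite{M-T} we have $Y=M$. Our cycle is then the characteristic cycle of $x\mapsto\tr(\Phi_x)$, which agrees with the description of the Lefschetz cycle obtained there in the complex case.

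\section{Microlocal index formula for local contributions}\label{sec:6}

\begin{thm}\label{thm:index}
Let $\sigma$ be any section of $T^*R^N$ over $Y$ such that $\langle\sigma,v\rangle>0$ outside $M$, for example the metric dual of $v$. Then
\[
c(F,\Phi)_M=\sharp\bigl([\sigma]\cap LC(F,\Phi)_M\bigr)=\sum_Vn_V\,e(\T_V,v).
\]
\end{thm}

Let us first explain the second equality. If $V$ is invariant, then $v$ is tangent to $V$ and defines a section of $\T_V$, whose zeros lie over $M$. Its inner product with the section induced by $\sigma$ is positive away from $M$. Hence $\sigma$ meets $T_V^*$ only over $M$, and a linear homotopy gives $e(\T_V,\sigma)=e(\T_V,v)$.

Let $\mu$ be the linear form on the span of the $\Eu_V$, for invariant $V$, such that $\mu(\Eu_V)=e(\T_V,v)$. We have to show that $c(F,\Phi)_M=\mu(\theta(F,\Phi))$. For a sheaf $L$ on a stratum $S$, we denote by $L_S$ its extension by zero.

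\begin{lem}\label{lem:stratum}
Let $S=V\setminus D$ be an invariant stratum, $L$ a local system on $S$, $\Psi$ an endomorphism of $L$, and $\Phi=\Psi\circ T_1^{-1}$. Then the index on $V$ is
\[
\ind(L_S,\Phi)=\tr(\Psi)\cdot\mu(\one_S).
\]
\end{lem}

\begin{proof}
Let $W$ and $D_J$ be as in \eqref{eq:incl}. Let $W^\sharp$ be the real oriented blow-up of $W$ along the $D_j$. Its points are the tuples $(w,(u_j))$, where $u_j$ is a closed real ray in the fiber of $\OO(D_j)$ at $w$ which contains the value of the canonical section. It is a manifold with corners whose interior is $S$. Hence $L$ extends to a local system $L^\sharp$ on $W^\sharp$, the endomorphism $\Psi$ extends as well, and $L_S=L^\sharp\otimes\Comp_S$. The flow acts on the line bundles $\OO(D_j)$, and so on $W^\sharp$. By Lemma \ref{lem:modif}, we may compute the index on $W^\sharp$.

By Lemma \ref{lem:orbit}, the fixed points of $\phi^s$ for $0<s\leq1$ lie in the compact part over $M$. We may therefore replace $(\phi,\Phi)$ by $(\phi^s,\Psi\circ T_s^{-1})$ with an infinitesimal $s>0$. Let $x\in W^\sharp$ be a fixed point of $\phi^s$. The closed definable set $\{u\in[0,1]\mid\phi^u(x)=x\}$ contains all positive integer multiples of $s$, so it contains an interval. By the group law it is then open, and hence equal to $[0,1]$. Thus the orbit of $x$ is constant, and the trace of $\Psi\circ T_s^{-1}$ on $L^\sharp_x$ is $\tr(\Psi)$. By Proposition \ref{prp:ind} (v) we obtain
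\[
\ind(L_S,\Phi)=\tr(\Psi)\cdot\ind(\Comp_S).
\]
By Lemma \ref{lem:modif} again, the last index may be computed on $W$. There the exact sequence
\[
0\longrightarrow\Comp_S\longrightarrow\Comp_W\longrightarrow\bigoplus_{|J|=1}\Comp_{D_J}\longrightarrow\bigoplus_{|J|=2}\Comp_{D_J}\longrightarrow\cdots
\]
gives $\ind(\Comp_S)=\sum_J(-1)^{|J|}\ind(\Comp_{D_J})$.

By Proposition \ref{prp:ind} (iv) and (vi), $\ind(\Comp_{D_J})$ is the usual fixed point index of $\phi^s$ on the manifold $D_J$, for any $0<s\leq1$. As $s\to0$, the quotient $(x-\phi^s(x))/s$ tends to $-v(x)$ uniformly on compact sets, where $v$ also denotes the generator of the lifted flow. The dimension being even, this index is $e(TD_J,v)$. As before, a linear homotopy identifies it with $e(TD_J,\sigma)$. By \eqref{eq:proj} and \eqref{eq:push}, the latter is the value of $\mu$ on the function $\chi(f_J^{-1}(x))$. The result now follows from \eqref{eq:incl}.
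\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:index}]
The strata of Lemma \ref{lem:theta} come from a filtration of $Y$ by invariant closed subspaces. Hence $G^{j\prime}|_Y$ has a filtration, compatible with $\Phi$, whose graded pieces are direct sums of the sheaves $L^j_S$. By Theorem \ref{thm:loc}, Proposition \ref{prp:ind} (iii), (iv) and Lemma \ref{lem:stratum}, we get
\[
c(F,\Phi)_M=\sum_S\sum_j(-1)^j\tr(\Psi^j_S)\,\mu(\one_S)=\sum_S\theta_S\,\mu(\one_S)=\mu(\theta(F,\Phi)).\qedhere
\]
\end{proof}

\section{Explicit description of local contributions}\label{sec:7}

We now eliminate the field $R$ from the numbers $e(\T_V,v)$. The ideal of $\nu_V^{-1}\Fix(\phi)$ contains a power of $I$. So this subspace and its normal cone in $\tl V$ are ordinary complex spaces, and the Segre class is defined as in \cite[Chapter 4]{Fulton}. For convergent data with an isolated zero, the next formula is \cite[Proposition 3.2]{L-Z}.

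\begin{prp}\label{prp:segre}
For every invariant irreducible $V\subset Y$, we have
\[
e(\T_V,v)=\int c^*(\T_V)\cap s\bigl(\nu_V^{-1}\Fix(\phi),\,\tl V\bigr).
\]
\end{prp}

\begin{proof}
Set $d=\dim V$. If $V\subset M$, then $\tl V$ is an ordinary compact complex space, and both sides equal $\int_{\tl V}c_d(\T_V)$.

Suppose that $V\not\subset M$. The dual of $\T_V$ is a quotient of $\nu_V^*\Omega^1_V$. Hence, by \eqref{eq:zero}, the zero scheme of the section $v$ of $\T_V$ is $\nu_V^{-1}\Fix(\phi)$. By Theorem \ref{thm:res}, there is a resolution $p\colon W\to\tl V$ on which this scheme becomes a divisor $E=\sum a_jE_j$. The $E_j$ are ordinary compact complex manifolds. We obtain an exact sequence of vector bundles
\[
0\longrightarrow\OO(E)\longrightarrow p^*\T_V\longrightarrow\mathcal Q\longrightarrow0,
\]
in which the canonical section of $\OO(E)$ is sent to $v$. The localized Euler class of that section is $\sum a_j[E_j]$, because $z\mapsto z^a$ has degree $a$ on $K$. Since Euler classes are multiplicative,
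\[
e(\T_V,v)=\sum_ja_j\int_{E_j}c_{d-1}(\mathcal Q)=\int\frac{c^*(p^*\T_V)}{1+c_1(\OO(E))}\cap[E].
\]
These are Chern numbers of holomorphic bundles on the $E_j$, so they are the same over $R$ as over $\Real$. The last expression is $\int c^*(\T_V)\cap p_*s(E,W)$. We conclude by the birational invariance of Segre classes \cite[Proposition 4.2]{Fulton}. Its proof applies here, as it rests on an equality of cycles of normal cones which can be checked over the rings $B_Q$.
\end{proof}

Theorem \ref{thm:index} and Proposition \ref{prp:segre} complete the proof of Theorem \ref{thm:main}. We turn to its consequences.

\begin{cor}\label{cor:naive}
If $Y_{\rm red}=M$, then \eqref{eq:naive} holds. This is the case, in particular, if $\phi$ fixes no non-zero vector of the normal cone of $M$ in $X$.
\end{cor}

\begin{proof}
For $V\subset M$ we have $\int_{\tl V}c_d(\T_V)=\int_V\Eu_V\,d\chi$ by \cite{MacPherson}, which gives the first assertion. If $Y_{\rm red}\neq M$, then some fiber of the normal cone of $M$ in $Y$ contains a non-zero vector. As $\phi$ is unipotent on this fiber, Borel's fixed point theorem gives an invariant line in it, and this line is fixed pointwise.
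\end{proof}

The last hypothesis is the one considered by Varshavsky \cite{Varshavsky} for algebraic varieties. In general, the deviation from \eqref{eq:naive} comes only from the subspaces $V\not\subset M$.

Next we consider iterates. Let $\Ev_M$ be the set of all eigenvalues of $d\phi$ on the Zariski tangent spaces of $X$ at the points of $M$. It is finite, since these are weights of $\OO_X/I^2$. The following result extends the stability of local indices under iteration, known from Shub--Sullivan \cite{S-S} for isolated fixed points on manifolds and from Iwasaki--Uehara \cite{I-U} for certain fixed curves on surfaces.

\begin{cor}\label{cor:iter}
Let $k\geq1$ be such that $\Ev_M\setminus\{1\}$ contains no $k$-th root of unity. Then $M$ is also a fixed point component of $\phi^k$, and
\[
c(F,\Phi^k)_M=\sum_ia_i\,\alpha_i^k ,
\]
where the finitely many numbers $a_i\in\Z$ and $\alpha_i\in\Comp^\times$ do not depend on $k$. The fixed point indices of $\phi^k$ and $\phi$ along $M$ are equal.
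\end{cor}

\begin{proof}
At $x\in M$, choose generators of the maximal ideal which have weights in $\Ev_M$. Those of weight $\lambda\neq1$ generate $\J_Y$ in the complete local ring. For $\phi^k$ they have weight $\lambda^k\neq1$, so they vanish on $\Fix(\phi^k)$. On $Y$ we have $\log\phi^k=kv$. Hence $\phi^k$ has the same fixed point scheme near $M$, the same formal center and the same linear form $\mu$ as $\phi$. Its trace function on $S$ is $\sum_j(-1)^j\tr((\Psi_S^j)^k)$, with $\Psi_S^j$ as in \eqref{eq:Psi}. Since $\mu(\one_S)\in\Z$, the formula follows. For $F=\Comp_X$ the trace function is $1$ for every $k$.
\end{proof}

In particular, let $X$ be compact and $p$ a sufficiently large prime. If the Lefschetz numbers of $\phi^p$ and $\phi$ differ, then $\phi$ has a point of exact period $p$, however singular $X$ and the fixed point set may be.

\begin{exm}
Let $X$ be a manifold and $x$ an isolated fixed point of multiplicity $m$, at which $1$ is a simple eigenvalue of $d\phi$. The other eigenvalues are arbitrary. Then $Y$ is a smooth formal curve, on which $v$ vanishes to order $m$. Let $\gamma$ be a non-constant arc of $Y$ and write $\theta=\theta(F,\Phi)$. Then $\theta=\theta(\gamma)\Eu_Y+(\theta(x)-\theta(\gamma))\Eu_{\{x\}}$, and therefore
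\[
c(F,\Phi)_x=\tr(\Phi_x)+(m-1)\,\theta(\gamma).
\]
Divergence occurs already in this case. For $\phi(z,w)=(z/(1+z),\,2w+z)$, the formal center at the origin is
\[
w=\sum_{k\geq0}(-1)^{k+1}\Bigl(\sum_{n\geq0}\frac{n^k}{2^{n+1}}\Bigr)z^{k+1}.
\]
\end{exm}

\begin{exm}
Let $X\subset\Comp^n$ be the cone over a smooth connected projective curve $C$ of degree $r$. Let $\phi(z)=z+h(z)+\cdots$ be a self-map of $X$ near the vertex, where $h$ is homogeneous of degree $k+1\geq2$ and has no zero on $X\setminus\{0\}$. Then $Y=\wh X$, and we have
\[
1=\Eu_Y+(1-\Eu_Y(0))\,\Eu_{\{0\}},\qquad\Eu_Y(0)=\chi(C)-r .
\]
The blow-up of the vertex dominates the Nash blow-up. On it $C^2=-r$, the Nash bundle has degree $\chi(C)-2r$ along $C$, and $\Fix(\phi)$ pulls back to $(k+1)C$. Hence $e(\T_Y,v)=(k+1)(\chi(C)+(k-1)r)$, and the fixed point index at the vertex is
\[
1+k\,\chi(C)+k^2r .
\]
For a line this is the multiplicity $(k+1)^2$. For a conic it is $\frac12((2k+1)^2+1)$, the mean of the indices of the two lifts of $\phi$ to the double cover $\Comp^2$.
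\end{exm}

\end{document}
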